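# Reliable Computation When a Constant Fraction of Every Layer Is Corrupted

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every Boolean circuit can be compiled, with polynomial overhead, into a circuit that computes correctly while an adversary corrupts a constant fraction of all bits at every time step. Inputs and outputs are encoded in one linear code, which depends only on the width $w$ of the original circuit. The best previous scheme (Anshu, Breuckmann, Golowich, Nguyen and Vazirani, FOCS 2026) tolerates a fraction $2^{-O(\log^{2/3}N)}$ of its $N$ bits. We give two deterministic constructions. The first uses $(1+\eta)w$ bits, for any constant $\eta>0$, and multiplies the depth by $O(w^{1/2+\eta})$. The second uses $\mathrm{poly}(w)$ bits and multiplies the depth by $O(\log w)$.

## 1. Introduction

### 1.1 The problem

Write $|z|$ for Hamming weight. A map between bit strings is *$b$-local* if each output bit depends on at most $b$ input bits and each input bit influences at most $b$ output bits. Such a map increases Hamming distances by a factor of at most $b$.

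A *circuit of width $w$ and depth $d$* is a sequence of $d$ 2-local maps $\mathbb F_2^w\to\mathbb F_2^w$, called *layers*. Using another standard gate set of bounded fan-in and fan-out changes width and depth by constant factors.

**Definition.** An *$(\varepsilon,\delta)$-scheme* for width $w$, with length $N$ and slowdown $\sigma$, consists of:

- a linear encoding $E:\mathbb F_2^w\to\mathbb F_2^N$ that can be decoded from $\delta N$ errors;
- a compiler that turns each circuit $f$ of width $w$ and depth $d$ into a circuit $(F_1,\dots,F_T)$ of width $N$ and depth $T\le\sigma d$.

We require the following for all $x$ and all $z_0,\dots,z_T\in\mathbb F_2^N$. If
$$|z_0+E(x)|\le\delta N\qquad\text{and}\qquad |z_t+F_t(z_{t-1})|\le\varepsilon N\quad(1\le t\le T),$$
then $|z_T+E(f(x))|\le\delta N$. The scheme is *explicit* if encoding, decoding and compiling take deterministic polynomial time.

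Thus an all-knowing adversary may corrupt a new set of $\varepsilon N$ bits in every layer. This includes idle bits and bits used for error correction. There is no noiseless side computation. The encoding is independent of $f$, so it cannot do the computation in advance.

The question is whether $\varepsilon$ and $\delta$ can be positive constants while $N$ and $\sigma$ are polynomial in $w$.

### 1.2 Previous work

Von Neumann's repetition scheme [vN] and its refinements [Pi] handle random faults. An adversary defeats them by corrupting all copies of one bit.

Gál and Szegedy [GS] introduced the model in which a constant fraction of each layer fails adversarially. Their construction for general circuits uses the PCP theorem and an input encoding that depends on the circuit and may reveal its output (see the discussion in [ABGNV]). Harrow, Hastings and Rao [HHR] also formulated the constant-fraction model, with inputs and outputs in a code of linear distance. For storage alone, expander codes tolerate a constant fraction [SS, CV].

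For general computation, Spielman's scheme [Sp] tolerates $\tilde O(N^{1/4})$ adversarial errors per step, as analyzed in [ABGNV]. The state of the art is due to Anshu, Breuckmann, Golowich, Nguyen and Vazirani [ABGNV, Theorem 1.1]. They tolerate $N/2^{O(\log^{2/3}N)}$ errors per step. For the weaker task of detecting faults, they reach $N/\mathrm{polylog}\,N$.

### 1.3 Results

We answer the question affirmatively.

**Theorem 1 (small width).** For every $\eta>0$ there are $\varepsilon,\delta>0$ such that, for all sufficiently large $w$, explicit $(\varepsilon,\delta)$-schemes for width $w$ exist with each of the following parameters:

- **(a)** length $N\le(1+\eta)w$ and slowdown $O(w^{1/2+\eta})$;
- **(b)** length $N=O(W)$ and slowdown $O(w^{1+\eta}/\sqrt W)$, for any given $W\in[w,w^2]$.

The implied constants depend only on $\eta$.

**Theorem 2 (small depth).** There are absolute constants $\varepsilon,\delta>0$ such that, for every $w\ge2$, there is an explicit $(\varepsilon,\delta)$-scheme for width $w$ with length $O(w^8)$ and slowdown $O(\log w)$.

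| Scheme | Errors per step | Length $N$ | Slowdown |
|---|---|---|---|
| [ABGNV] | $N/2^{O(\log^{2/3}N)}$ | $w\cdot2^{O(\log^{2/3}N)}$ | $2^{O(\log^{2/3}N)}$ |
| [ABGNV], detection only | $N/(\log N)^{O(1/\eta)}$ | $w^{1+\eta}$ | $(\log N)^{O(1/\eta)}$ |
| Theorem 1(a) | $\Omega(N)$ | $(1+\eta)w$ | $O(w^{1/2+\eta})$ |
| Theorem 1(b), $W=w^2$ | $\Omega(N)$ | $O(w^2)$ | $O(w^\eta)$ |
| Theorem 2 | $\Omega(N)$ | $O(w^8)$ | $O(\log w)$ |

The number of errors tolerated is optimal up to a constant, which we have not optimized. Theorem 1(a) also improves the length of [ABGNV], and Theorem 2 improves its slowdown. We do not improve both at once: the product of length and slowdown is smaller in [ABGNV].

### 1.4 Method and credits

A related construction is the crash-tolerant Congested Clique compiler of Censor-Hillel, Fischer, Gelles and Soto [CFGS]. It keeps the whole state encoded and retrieves the symbols it needs by *deterministic, load-balanced local decoding*. It repeatedly *doubles* the number of decoders to defeat an adversary who targets them. Its derandomization relies on knowing which positions are erased.

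Here the error positions are unknown, and a doubling occurs within the decoder itself. Decoding is split into logarithmically many stages. In a stage, every position makes two fixed queries and is queried twice. The stage halves the length of the word being decoded and doubles the number of its copies. Every intermediate word lies in the same expander code, so errors can be reduced between stages. At the end, one message bit fills the whole register (Section 4).

For Theorem 2 we process all message bits in parallel. We construct an expander code with a large symmetry group, in which the required linear operations are sums of a few coordinate permutations (Section 6).

Several other ingredients have precedents:

- Operating on one axis of a tensor code at a time appears in [Sp, ABGNV].
- Meir [Me] obtains multiplication from tensor products.
- Code automorphisms serve as logical operations in [Sp, GHS, GR].
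- Our halving map resembles the folding step of FRI [BBHR].
- Gradually lowering the level of encoding is used against stochastic quantum noise in [CFG].

### 1.5 Notation

We write $\odot$ for the pointwise product and $\mathbf 1$ for the all-ones word. The matrix unit $e_{ts}$ sends basis vector $s$ to basis vector $t$ and sends the others to zero. For a permutation $\alpha$, let $(x^\alpha)_i=x_{\alpha(i)}$.

The dependency graph of a layer $f$ extends to a 2-regular bipartite multigraph, which splits into two perfect matchings. Hence there are permutations $\alpha,\beta$ and fixed vectors $\kappa_0,\dots,\kappa_3$ with
$$f(x)=\kappa_0+\kappa_1\odot x^\alpha+\kappa_2\odot x^\beta+\kappa_3\odot x^\alpha\odot x^\beta. \tag{1}$$

## 2. Reduction to a noiseless problem

A linear code $D\subseteq\mathbb F_2^n$ is *$(b,\rho)$-stable*, where $0<\rho<1$, if there is a $b$-local map $R:\mathbb F_2^n\to\mathbb F_2^n$ such that
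$$|R(c+\xi)+c|\le|\xi|/2\qquad\text{whenever }c\in D\text{ and }|\xi|\le\rho n.$$
Iterating $R$ corrects $\rho n$ errors. Since $R$ fixes codewords, every nonzero codeword has weight greater than $\rho n$.

**Lemma 3.** If $D$ and $D'$ are $(b,\rho)$-stable, then $D\otimes D'$ is $(b^{2s},\rho^2/2)$-stable, where $s=\lceil\log_2(6/\rho)\rceil$. Consequently $D^{\otimes r}$ is stable with parameters that depend only on $b,\rho,r$.

*Proof.* View codewords as matrices whose rows lie in $D\subseteq\mathbb F_2^n$ and whose columns lie in $D'\subseteq\mathbb F_2^{n'}$. Apply $R^s$ to every row, and then $(R')^s$ to every column. This map is $b^{2s}$-local.

Suppose there are initially $t\le\rho^2nn'/2$ errors. Call a row *bad* if it initially has more than $\rho n$ errors. There are at most $t/(\rho n)\le\rho n'/2$ bad rows. After the row phase, the other rows contain at most $2^{-s}t$ errors in total. No row's error count grows by a factor of more than $1/\rho$, so the whole matrix then has at most $t/\rho$ errors.

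A column that now has more than $\rho n'$ errors has more than $\rho n'/2$ of them outside the bad rows. So there are at most $2^{1-s}t/(\rho n')$ such columns. After the column phase, they contain at most $2^{1-s}t/\rho$ errors, and the other columns contain at most $2^{-s}t/\rho$. The sum is at most $t/2$. ∎

A *program* operates on $K$ registers, each holding a word of $\mathbb F_2^n$. A *$b$-local step* overwrites one register with a $b$-local function of at most two registers, which may include the target. A program is a fixed sequence of steps. A noiseless run is *safe* for $D$ if every register holds a codeword of $D$ at all times. A step need not preserve $D$ on inputs that do not arise in the run.

**Lemma 4.** For every $b$ there is a constant $A$ with the following property. For all $\rho$ and $K^*$ there are $\varepsilon,\delta>0$ for which the statement below holds.

Let $D\subseteq\mathbb F_2^n$ be $(b,\rho)$-stable, let $K\le K^*$, and let $\mathrm{Enc}:\mathbb F_2^w\to D^K$ be linear and injective. Suppose that for every layer $f$, some program of at most $\sigma$ $b$-local steps takes $\mathrm{Enc}(x)$ safely to $\mathrm{Enc}(f(x))$ for every $x$. Then there is an $(\varepsilon,\delta)$-scheme with length $N=(K+A)n$ and slowdown $O_{b,K^*}(\sigma)$.

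*Proof.* Any $b$-local step can be implemented by a circuit of depth $d_0$ with a work area of $An$ extra bits, where $d_0$ and $A$ depend only on $b$. Copy the source registers into the work area. Make $b$ copies of each bit using binary trees. Compute each output bit from its own copies by a circuit of constant size. Finally, write the result and zero the work area. Identity gates carry the registers along in the meantime. The old contents of the work area are never used.

Put $s=\lceil\log_2(2b+2)\rceil$. Replace each program step by a *block*, consisting of that step followed by $s$ applications of $R$ to each register in turn. Each application is itself a $b$-local step. So a block has depth at most $d_1=(1+sK^*)d_0$. Define
$$E(x)=(\mathrm{Enc}(x),0),\qquad \delta=\frac{\rho}{(b+1)(K^*+A)},\qquad\varepsilon=2^{-d_1-1}\delta.$$

The *ideal state* is the state of the safe run, with a zero work area. Suppose a block starts within distance $\delta N$ of the ideal state.

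First run the block without new faults. After the program step, the distance from the new ideal state is at most $(b+1)\delta N\le\rho n$. All ideal registers are codewords, so the applications of $R$ reduce this distance to at most $2^{-s}(b+1)\delta N\le\delta N/2$.

Now compare this run with a faulty run from the same starting state. Each layer at most doubles the distance between them and then adds at most $\varepsilon N$. They therefore end within $2^{d_1}\varepsilon N=\delta N/2$ of each other.

So the faulty run ends the block within $\delta N$ of the ideal state. Induction over blocks proves correctness. Since $\delta N\le\rho n$, we can decode $E$ by iterating $R$ and then inverting $\mathrm{Enc}$. ∎

It remains to construct safe programs for stable codes.

## 3. Expander codes

A *$\lambda$-expander of degree $\Delta$* is a finite set $\Omega$ with permutations $\pi_1,\dots,\pi_\Delta$ such that $\|M-J\|\le\lambda$. Here $M$ is the operator on $\mathbb R^\Omega$ given by $(Mf)(\omega)=\frac1\Delta\sum_if(\pi_i\omega)$, the operator $J$ replaces a function by its mean, and the norm is the spectral norm.

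A word $c\in\mathbb F_2^{\Omega\times[\Delta]}$ has two *views* at each $\omega$: the first view $(c(\omega,i))_i$ and the second view $(c(\pi_i\omega,i))_i$. The views of each kind partition the coordinates. Given a linear code $B\subseteq\mathbb F_2^\Delta$, the Tanner code $\mathcal T(\Omega)$ consists of the words all of whose views lie in $B$.

The following lemma is the standard analysis of [SS, Ze].

**Lemma 5.** For every $\nu\in(0,1/2]$ there are $\lambda,\rho>0$ with the following property. For each $\Delta$ there is a linear code $B\subseteq\mathbb F_2^\Delta$ of codimension at most $\nu\Delta/2$ such that, for every $\lambda$-expander $\Omega$ of degree $\Delta$, the code $\mathcal T(\Omega)$ contains $\mathbf 1$, has rate at least $1-\nu$, and is $(\Delta^2,\rho)$-stable.

*Proof.* Choose $\theta\in(0,1/4)$ with $H(2\theta)\le\nu/2$, where $H$ is binary entropy. Put $\rho=\theta^2/2$ and $\lambda^2=\theta^3/8$.

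Let $B$ be maximal among the linear codes that contain $\mathbf 1$ and have distance at least $2\theta\Delta$. By maximality, the balls of radius $2\theta\Delta$ around its codewords cover $\mathbb F_2^\Delta$. So its codimension is at most $H(2\theta)\Delta\le\nu\Delta/2$. Clearly $\mathbf 1\in\mathcal T(\Omega)$, and counting constraints gives the rate.

Let $R$ replace each first view by a nearest word of $B$, and then do the same for each second view. This map is $\Delta^2$-local. A view with fewer than $\theta\Delta$ errors is decoded correctly.

Suppose a fraction $x\le\rho$ of the coordinates is wrong. Let $S$ be the set of $\omega$ whose first view has at least $\theta\Delta$ errors. Its density $\mu$ satisfies $\mu\le x/\theta\le\theta/2$. After the first phase, all errors lie in $S\times[\Delta]$. The second view at $\omega$ is therefore decoded correctly unless $(M1_S)(\omega)\ge\theta$.

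The mean of $(M1_S-\mu)^2$ is at most $\lambda^2\mu$. So the fraction of such $\omega$ is at most
$$\frac{\lambda^2\mu}{(\theta/2)^2}\le\frac{4\lambda^2x}{\theta^3}=\frac x2 .$$
This also bounds the final fraction of errors. ∎

**Lemma 6.** For every $\lambda>0$ there are $\Delta\ge2$ and explicit $\lambda$-expanders $\Omega_0,\Omega_1,\dots$ of degree $\Delta$ with $|\Omega_j|=2^j$, together with two-to-one maps $\Omega_j\to\Omega_{j-1}$ that commute with each $\pi_i$.

*Proof.* Let $\Omega_j=\mathbb Z/2^{\lceil j/2\rceil}\times\mathbb Z/2^{\lfloor j/2\rfloor}$, with the reduction maps between them. Consider the eight maps that send $(x,y)$ to
$$(x\pm2y,\,y),\quad(x\pm(2y+1),\,y),\quad(x,\,y\pm2x),\quad(x,\,y\pm(2x+1)).$$
The two moduli differ by a factor of at most two, so these are well-defined permutations. They commute with reduction.

On $(\mathbb Z/q)^2$, for every $q$, these maps define an 8-regular graph whose second eigenvalue is at most $5\sqrt2<8$. This is the Margulis–Gabber–Galil expander; see [HLW, Theorem 8.2]. It covers the case of even $j$. For odd $j$ the same bound follows by pulling eigenfunctions back to $\Omega_{j+1}$.

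Add eight copies of the identity, which makes the averaging operator positive semidefinite. Then take as the $\pi_i$ all words of a sufficiently large constant length in these sixteen maps. ∎

## 4. Deterministic decoding by doubling

Fix $\nu$. Take $\lambda$ and $\rho$ from Lemma 5, the tower from Lemma 6, and the corresponding code $B$. For $\ell\ge1$, let $C=\mathcal T(\Omega_\ell)$. Its length is $n=2^\ell\Delta$.

**Lemma 7.** For every $k\le\dim C$ there is an injective linear map $U:\mathbb F_2^k\to C$ with the following property. For each $t\in[k]$, a program with two registers and $O(k\ell)$ linear $\Delta$-local steps takes $U(x)$ safely to $x_t\mathbf 1$, for every $x$.

*Proof.* **Folding.** Let $p_j:\Omega_\ell\to\Omega_j$ be the projection. For $c'\in\mathcal T(\Omega_j)$, its *pullback* $(\omega,i)\mapsto c'(p_j\omega,i)$ has the same set of views as $c'$, so it lies in $C$. Let $C_j\subseteq C$ be the space of these pullbacks. A word of $C_j$ consists of $2^{\ell-j}$ copies of a word of $\mathcal T(\Omega_j)$.

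For $j\ge1$, let $\iota_j$ exchange the two points in each fiber of $\Omega_j\to\Omega_{j-1}$. Each $\pi_i$ maps fibers bijectively to fibers, so it commutes with $\iota_j$. Hence composition with $\iota_j$ preserves $\mathcal T(\Omega_j)$. Moreover, an $\iota_j$-invariant word of $\mathcal T(\Omega_j)$ descends to a word on $\Omega_{j-1}\times[\Delta]$ with the same set of views. That word lies in $\mathcal T(\Omega_{j-1})$.

The fibers of $p_j$ have equal size, so there is a permutation $\tau_j$ of $\Omega_\ell$ with $p_j\tau_j=\iota_jp_j$. Define the 2-local linear map
$$(\Phi_jc)(\omega,i)=c(\omega,i)+c(\tau_j\omega,i).$$
If $c$ is the pullback of $c'\in\mathcal T(\Omega_j)$, then $\Phi_jc$ is the pullback of $c'+c'\circ\iota_j$. This is an $\iota_j$-invariant codeword, and it vanishes exactly when $c'$ is $\iota_j$-invariant. Therefore
$$\Phi_j(C_j)\subseteq C_{j-1}\qquad\text{and}\qquad C_j\cap\ker\Phi_j\subseteq C_{j-1}. \tag{2}$$

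**Extracting one bit.** We claim that for every nonzero subspace $V\subseteq C$ there is a nonzero linear functional $\varphi$ on $V$, and a sequence of at most $\ell+1$ linear steps, taking each $v\in V$ safely to $\varphi(v)\mathbf 1$.

Go through $j=\ell,\dots,1$, maintaining that the current image $V'$ of $V$ is a nonzero subspace of $C_j$. If $\Phi_j(V')\ne0$, apply $\Phi_j$. Otherwise do nothing. In both cases, (2) shows that the new image is a nonzero subspace of $C_{j-1}$. These choices depend only on $V$, so they are made at compile time.

At the end, the image is a nonzero subspace of $C_0$. For its words, $c(\omega,i)$ does not depend on $\omega$. Choose $i_0$ such that $c(\cdot,i_0)=1$ for some word $c$ in the image. In the last step, each position $(\omega,i)$ copies position $(\omega,i_0)$. This step is $\Delta$-local and its output is $0$ or $\mathbf 1$. The composite map is linear and nonzero on $V$, which proves the claim.

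**Extracting any bit.** Choose $V_1\subseteq C$ of dimension $k$. For $t=1,\dots,k$, let $\varphi_t$ be the functional given by the claim for $V_t$. Choose $u_t\in V_t$ with $\varphi_t(u_t)=1$, and put $V_{t+1}=\ker\varphi_t$. The $u_t$ are linearly independent. Define
$$U(x)=\sum_tx_tu_t.$$

The word $c_s=\sum_{t\ge s}x_tu_t$ lies in $V_s$ and satisfies $\varphi_s(c_s)=x_s$. Suppose the first register holds $c_s$. Copy it to the second register and convert the copy to $x_s\mathbf 1$. Then add $(x_s\mathbf 1)\odot u_s$ to the first register. This is a linear 2-local step, and it leaves $c_{s+1}$.

Starting from $c_1=U(x)$, repeat this until the first register holds $c_t$. Then convert $c_t$ to $x_t\mathbf 1$. ∎

## 5. Proof of Theorem 1

We may assume $\eta\le1$. Fix an even integer $r=2h\ge12/\eta$. Implied constants in this section depend only on $\eta$.

We will use $C$ and $U$ from Section 4 with $n=O(k)$. The programs of Lemma 7 then take $O(k^2)$ steps. Registers hold words of $D=C^{\otimes r}$, which is stable with constant parameters by Lemmas 3 and 5. An array $X\in\mathbb F_2^{[k]^r}$ is stored as $U^{\otimes r}X$. Loading a fixed array, copying an array and adding two arrays each take one safe step.

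### 5.1 Operations on arrays

Suppose a register holds $(\Lambda_1\otimes\dots\otimes\Lambda_r)X$, where each $\Lambda_i:\mathbb F_2^k\to C$ is linear and $\Lambda_a=U$. Run the program of Lemma 7 for index $s$ on all lines in direction $a$ simultaneously. The steps remain $\Delta$-local.

Because the steps are linear, every word they produce has the same form, with $\Lambda_a$ replaced by another linear map into $C$. So the run is safe for $D$. At the end, $\Lambda_a$ has become $x\mapsto x_s\mathbf 1$. We call this *reading position $s$ on axis $a$*.

If we next multiply each line in direction $a$ pointwise by $u_t$, then $\Lambda_a$ becomes $Ue_{ts}$. Thus, in $O(k^2)$ safe steps, we can apply to a stored array the operator $e^{(a)}_{ts}$, which acts as $e_{ts}$ on axis $a$ and as the identity on the other axes.

A *column* is a set $[k]^h\times\{j\}$ with $j\in[k]^h$. For $h\le r'\le r$, the box
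$$Q=[k]^{r'}\times\{1\}^{r-r'}$$
is a union of $q=k^{r'-h}$ columns.

**Lemma 8.** For stored arrays supported on $Q$, the following can be computed safely with $O(1)$ scratch registers:

1. the product $X\odot Y$, in $O(qk^3)$ steps;
2. the array $X^\alpha$, for any fixed permutation $\alpha$ of $Q$, in $O(qk^5)$ steps.

*Proof.* (1) Fix a column $j$, and let $x,y\in\mathbb F_2^{[k]^h}$ be the restrictions of $X,Y$ to it. In a copy of the register storing $X$, read position $j_a$ on axis $h+a$ for $a=1,\dots,h$. This gives $(U^{\otimes h}x)\otimes\mathbf 1$.

Do the same for $Y$, and exchange the first $h$ axes with the last $h$. This gives $\mathbf 1\otimes(U^{\otimes h}y)$. The pointwise product of these two registers is the codeword $U^{\otimes r}(x\otimes y)$.

Now, for $a=1,\dots,h$, apply the operator
$$\sum_{s\in[k]}e^{(a)}_{ss}\,e^{(h+a)}_{j_as},$$
accumulating its terms one at a time. Together these operators delete the entries at positions $(i,i')\in[k]^h\times[k]^h$ with $i\ne i'$, and move the entry at $(i,i)$ to $(i,j)$. The resulting array equals $x\odot y$ on column $j$ and is zero elsewhere. This takes $O(k^3)$ steps. Add up the results over the $q$ columns.

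(2) We use the Beneš decomposition [Be]: every permutation of $[k]^{r'}$ is a product of $2r'-1$ permutations, each of which changes only one coordinate.

To recall the proof, let $\psi$ permute $I\times[k]$. Form the $k$-regular bipartite multigraph that has, for each point $z$, an edge from the $I$-coordinate of $z$ to that of $\psi(z)$. Properly color its edges with $k$ colors. If $z=(p,s)$ has color $\chi$ and $\psi(z)=(p',s')$, route it as
$$(p,s)\to(p,\chi)\to(p',\chi)\to(p',s').$$
The middle move is a permutation of $I$ for each color. Recurse on these permutations in parallel.

A permutation that changes only coordinate $a$ acts on arrays by
$$X\mapsto\sum_{s,t}e^{(a)}_{ts}(Z_{ts}\odot X),$$
where the fixed array $Z_{ts}$ indicates the points of $Q$ whose $a$-th coordinate goes from $s$ to $t$. By part (1), this takes $O(k^2\cdot qk^3)$ steps. ∎

Each program below ends by resetting its scratch registers to zero.

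### 5.2 Proof of part (b)

Take $\nu=1/2$ and $k=\lceil W^{1/r}\rceil$. Let $\ell\ge1$ be least with $n\ge2k$. Then $k\le\dim C$ and $n=O(k)$. Let $r'\ge h$ be least with $k^{r'}\ge w$. Store the $w$ bits in $Q$, padded with zeros.

By (1) and Lemma 8, a layer takes $O(qk^5)$ safe steps. If $r'=h$, then $q=1\le w/\sqrt W$. Otherwise $k^{r'}<kw$, and so $q<kw/\sqrt W$. Also $k^6=O(w^{12/r})=O(w^\eta)$.

Lemma 4 now gives slowdown $O(w^{1+\eta}/\sqrt W)$ and length $O(n^r)=O(W)$. ∎

### 5.3 Proof of part (a)

We split the data among many registers, so that the scratch space is a small fraction of the total. We first arrange for layers to be computed almost in place. A *pair layer* applies gates to disjoint sets of at most two wires and leaves the other wires unchanged.

**Lemma 9.** For $0<\gamma<1$, a layer of width $w$ can be computed by $O(1/\gamma)$ pair layers on $w'=w+2\lceil\gamma w\rceil+1$ wires. The extra wires start and end at zero.

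*Proof.* Write the layer as in (1). The input $x_{\beta(i)}$ is used only by outputs $i$ and $\alpha^{-1}\beta(i)$. List the outputs along the cycles of $\alpha^{-1}\beta$, one cycle after another. Once the first $p$ outputs have been computed, at least $p-1$ inputs are no longer needed. So at most $w+1$ values must be kept, and at least $2\lceil\gamma w\rceil$ wires are free.

Process the list in batches of $\lceil\gamma w\rceil$ outputs. For each batch, one pair layer copies the first arguments to free wires, another copies the second arguments, and a third computes the outputs.

Every permutation is a product of two involutions, so two layers of swaps then put the outputs in place. A last layer zeroes the other wires. ∎

Choose $\nu\le1/2$ with $(1-\nu)^{-r}\le1+\eta/4$. Let $\gamma>0$ be a small constant, fixed below. For large $w$, let $\ell$ be greatest with $n^r\le\gamma w$. Then $n^r>2^{-r}\gamma w$.

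Put $k=\lceil(1-\nu)n\rceil\le\dim C$ and $Q=[k]^r$. Store the $w'$ bits in $L=\lceil w'/k^r\rceil$ registers. The number $L$ is bounded in terms of $\eta$ and $\gamma$.

To perform a pair layer, divide its gates into at most $L^2$ groups, according to the registers that contain their wires. Consider one group, acting on arrays $X$ and $X'$, possibly the same array. The new value of $X$ has the form
$$\kappa_0+\kappa_1\odot X+\kappa_2\odot Y+\kappa_3\odot X\odot Y,$$
where $Y$ lists the values on the partner wires. The partner map is injective, and partial injections extend to permutations. Hence
$$Y=Z\odot X^{\alpha}+Z'\odot(X')^{\alpha'}$$
for fixed arrays $Z,Z'$ and permutations $\alpha,\alpha'$. The new value of $X'$ has the same form. Compute both new arrays in scratch registers using Lemma 8, and then write them back.

An original layer therefore takes $O(k^{h+5})$ safe steps. Since $k^r\le w$, this is $O(w^{1/2+\eta})$.

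The number $K_0$ of scratch registers and the constant $A$ of Lemma 4 do not depend on $\gamma$ or $L$. For large $w$ we have $w'\le(1+3\gamma)w$. So Lemma 4 gives
$$N=(L+K_0+A)n^r\le(1+\eta/4)(1+3\gamma)w+(1+K_0+A)\gamma w.$$
This is at most $(1+\eta)w$ once $\gamma$ is small enough in terms of $\eta$. ∎

## 6. Proof of Theorem 2

Let $m=\lceil\log_2w\rceil$ and $V=(\mathbb F_2^2)^{\otimes m}$. Denote its standard basis by $(v_i)_{i\in\{0,1\}^m}$, and write $v_0$ for the vector indexed by $0^m$. Regard $\mathbb F_2^w$ as a coordinate subspace of $V$. The group $G=\mathrm{GL}_2(\mathbb F_2)^m$, of order $6^m$, acts on $V$ factor by factor.

Every $2\times2$ matrix unit is a sum of two invertible matrices. Indeed $e_{01}=I+(I+e_{01})$, and the other units are obtained by permuting rows and columns. Writing $e^{(a)}_{ts}$ for a matrix unit acting on factor $a$, we conclude that
$$\text{each }e^{(a)}_{ts}\text{ is the sum of the actions of two elements of }G. \tag{3}$$
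Products of these operators span all linear maps on $V$. So the only $G$-invariant subspaces of $V$ are $0$ and $V$.

### 6.1 A symmetric stable code

**Lemma 10.** There are a code $C$ of length $n=O(m6^m)$ and an injective linear map $P:V\to C$ such that:

1. $C$ contains $\mathbf 1$ and is $(b,\rho)$-stable for absolute constants $b,\rho$;
2. for each $g\in G$, a fixed permutation of coordinates takes $P(v)$ to $P(gv)$ for all $v\in V$.

*Proof.* Take $\lambda$ and $\rho$ from Lemma 5 with $\nu=1/2$.

**The expander.** We use the derandomized Alon–Roichman theorem [AR, WX]. It states that, for every fixed $\lambda'>0$ and every finite group $G$, one can find in deterministic time $\mathrm{poly}(|G|)$ a symmetric multiset $S\subseteq G$ of size $O(\log|G|)$ such that the maps $g\mapsto sg$, for $s\in S$, form a $\lambda'$-expander. Apply it with $\lambda'=\lambda/4$.

Let $Y$ be a $(\lambda/4)$-expander from Lemma 6 whose size is the least power of two that is at least $4|S|/\lambda$. Denote its permutations by $\pi_i$ and its averaging operator by $M_Y$. Choose a map $s:Y\to S$ whose fibers are as equal in size as possible, counting $S$ with multiplicity. The operator
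$$(M_Gf)(g)=\mathbb E_y\,f(s(y)g)$$
differs in norm from the averaging operator of $S$ by at most $|S|/|Y|\le\lambda/4$. Hence $\|M_G-J\|\le\lambda/2$.

On $\Omega=G\times Y$, take the zig-zag permutations [RVW]
$$(g,y)\mapsto\bigl(s(\pi_iy)\,g,\ \pi_{i'}\pi_iy\bigr),$$
one for each pair $(i,i')$. Their averaging operator is $(I\otimes M_Y)\Pi(I\otimes M_Y)$, where $(\Pi f)(g,y)=f(s(y)g,y)$. Replacing both copies of $M_Y$ by $J$ changes this operator by at most $\lambda/2$ in norm, and yields $M_G\otimes J$. So $\Omega$ is a $\lambda$-expander, of some constant degree $\Delta$.

Reindex its permutations by $i\in[\Delta]$. They have the form
$$(g,y)\mapsto(\gamma_{y,i}\,g,\ \bar\pi_iy),\qquad\gamma_{y,i}\in G.$$
Let $C=\mathcal T(\Omega)$, with $B$ from Lemma 5. This code has the stated length and satisfies property 1.

**The encoder.** For linear functionals $\varphi_{y,i}\in V^*$ to be chosen, define
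$$P(v)\bigl((g,y),i\bigr)=\varphi_{y,i}(gv).$$
For every $y\in Y$ and every $\beta$ in a basis of $B^\perp$, impose the two equations
$$\sum_i\beta_i\,\varphi_{y,i}=0,\qquad\sum_i\beta_i\,\bigl(\varphi_{\bar\pi_iy,\,i}\circ\gamma_{y,i}\bigr)=0$$
in $V^*$. Evaluating them at $gv$ shows that both views of $P(v)$ at $(g,y)$ lie in $B$. So they imply $P(V)\subseteq C$.

Since $\dim B^\perp\le\Delta/4$, these amount to at most $\frac12|Y|\Delta\dim V$ homogeneous scalar equations in $|Y|\Delta\dim V$ unknowns. Choose a nonzero solution. Then $P\ne0$.

For $g'\in G$ we have
$$P(g'v)\bigl((g,y),i\bigr)=P(v)\bigl((gg',y),i\bigr).$$
This proves property 2. It also shows that $\ker P$ is $G$-invariant. Since $\ker P\ne V$, the map $P$ is injective. ∎

### 6.2 The program

Registers hold words of $D=C^{\otimes3}$, which is stable with absolute constants by Lemma 3. A vector $x\in V$ is stored as $P(x)\otimes\mathbf 1\otimes\mathbf 1$. Loading a constant, copying and adding each take one safe step. We use two further kinds of step.

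**Matching indices.** For $a\in[m]$, define operators on $V\otimes V$ by
$$\Gamma_a=\sum_{s\in\{0,1\}}e^{(a)}_{0s}\otimes e^{(a)}_{0s},\qquad\Theta_a=\sum_{s\in\{0,1\}}e^{(a)}_{ss}\otimes e^{(a)}_{0s}.$$
If $i\ne j$, then both $\Gamma_1\cdots\Gamma_m$ and $\Theta_1\cdots\Theta_m$ send $v_i\otimes v_j$ to zero. On the remaining basis vectors,
$$\Gamma_1\cdots\Gamma_m(v_i\otimes v_i)=v_0\otimes v_0,\qquad\Theta_1\cdots\Theta_m(v_i\otimes v_i)=v_i\otimes v_0.$$

By (3), each $\Gamma_a$ and each $\Theta_a$ is a sum of eight elements of $G\times G$. By Lemma 10, we can apply it to the first two message factors of a word in $P(V)\otimes P(V)\otimes C$ by summing eight coordinate permutations of that word. This is one 8-local step. It is safe, because the result again lies in $P(V)\otimes P(V)\otimes C$.

**Spreading.** Put $p=P(v_0)$. This is a nonzero codeword, so its weight exceeds $\rho n$. Choose a map $\psi$ from the $n$ coordinates of $C$ to the support of $p$, with all fibers of size at most $\lceil1/\rho\rceil$. The linear map $c\mapsto c\circ\psi$ is $\lceil1/\rho\rceil$-local and sends $p$ to $\mathbf 1$. Applied along one axis, it replaces a tensor factor $p$ by $\mathbf 1$.

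These steps implement the two operations that (1) requires.

*Any fixed linear map $\Lambda:V\to V$.* Multiply $P(x)\otimes\mathbf 1\otimes\mathbf 1$ pointwise by the fixed word
$$\mathbf 1\otimes\sum_jP(v_j)\otimes P(\Lambda v_j).$$
The result is $\sum_jP(x)\otimes P(v_j)\otimes P(\Lambda v_j)$. Applying $\Gamma_1,\dots,\Gamma_m$ turns it into $p\otimes p\otimes P(\Lambda x)$. Spread along the first two axes and permute the axes. This gives $P(\Lambda x)\otimes\mathbf 1\otimes\mathbf 1$.

*The pointwise product.* Permute the axes of the register storing $y$ to obtain $\mathbf 1\otimes P(y)\otimes\mathbf 1$. Its pointwise product with the register storing $x$ is $P(x)\otimes P(y)\otimes\mathbf 1$. Applying $\Theta_1,\dots,\Theta_m$ gives $P(x\odot y)\otimes p\otimes\mathbf 1$. Spread along the second axis.

Both procedures take $m+O(1)$ steps, and every intermediate word lies in $D$. By (1), a layer takes $O(m)$ safe steps on a constant number of registers, including the steps that reset the scratch registers. Lemma 4 gives slowdown $O(\log w)$ and length
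$$N=O(n^3)=O\bigl(w^{3\log_26}\log^3w\bigr)=O(w^8),$$
since $3\log_26<7.76$. ∎

**Explicitness of both theorems.** The expanders are constructed in polynomial time. The code $B$ has constant length. Every other choice requires only linear algebra or bipartite matching on instances of polynomial size. So all the schemes are explicit.

## 7. An open question

Can a constant fraction of faults be tolerated with length $w^{1+o(1)}$ and slowdown $w^{o(1)}$ simultaneously? Our bottleneck is multiplication. We multiply by forming outer products, so a register of $N$ bits performs only about $\sqrt N$ useful multiplications at a time. The good locally testable codes with a multiplication property reported in [Hol] may help, if they can be given both stability and a safe reading procedure.
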